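\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Inverse problem for the non-linear optical response]{The Non-linear Optical Response Determines a Many-body Schr\"odinger Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the identification of the Hamiltonian of $N$ interacting quantum particles in $\R^3$ from the total current induced by spatially uniform electric pulses. The particles start in an unknown bound state, and the potentials may have Coulomb singularities. We show that the expansion of the current in powers of the field strength, known on an arbitrarily short time interval, determines $N$, the pair interaction, and the external potential up to a translation. If only the average over all orientations is known, the same holds up to a proper rigid motion. In particular, the non-linear response of a randomly oriented molecule with clamped nuclei determines the charges and the relative positions of the nuclei, including their handedness. No controllability or non-degeneracy of the spectrum is assumed.
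\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge1$, $x=(x_1,\dots,x_N)\in\R^{3N}$, $p_j:=-i\nabla_{x_j}$ and $P:=\sum_jp_j$. For a function $u$ on $\R^3$, let $u^\sharp$ denote multiplication by $\sum_ju(x_j)$. We work with the Hamiltonian
\begin{equation}\label{H}
H:=L+v^\sharp+W,\qquad L:=\frac12\sum_{j=1}^N|p_j|^2,\qquad W:=\sum_{j<l}w(x_j-x_l)
\end{equation}
on $L^2(\R^{3N};\mathbb C^q)$. The factor $\mathbb C^q$ allows for spin, and the statistics of the particles play no role. The external potential $v$ and the interaction $w$ are real, $w$ is even, and
\begin{equation}\label{class}
v\in L^2+\dot H^1,\qquad \|vf\|_{L^2}\le C\|f\|_{H^1}\ \text{ for } f\in H^1(\R^3),\qquad w\in L^2+C_0 .
\end{equation}
Here $\dot H^1:=\{f\in L^6(\R^3):\nabla f\in L^2\}$, and $C_0$ is the space of continuous functions vanishing at infinity. The operator $H$ is self-adjoint on the Sobolev space $H^2$. By Hardy's inequality, \eqref{class} holds for a molecule with clamped nuclei, that is for
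\begin{equation}\label{molecule}
v(y)=-\sum_{k=1}^{M}\frac{Z_k}{|y-y_k|},\qquad w(y)=\frac1{|y|},
\end{equation}
where $Z_k>0$ and the points $y_k$ are distinct.

Let $\Psi^0$ be a normalized eigenfunction of $H$, with eigenvalue $E$. We call $\cS=(N,v,w,\Psi^0)$ a \emph{system}. Necessarily $v\ne0$, since otherwise the centre of mass moves freely and $H$ has no eigenvalue. The density $\rho$ of $\Psi^0$ is defined by $\int f\rho=\la\Psi^0,f^\sharp\Psi^0\ra$ for $f\in C_0$.

For $T>0$, $\epsilon\in\R$ and a pulse $A\in C_c^\infty((0,T);\R^3)$, consider the initial value problem (IVP)
\begin{equation}\label{IVP}
\begin{cases}
i\partial_t\Phi=\Big(\frac12\sum_{j}|p_j+\epsilon A(t)|^2+v^\sharp+W\Big)\Phi,\quad 0<t<T,\\
\Phi(0)=\Psi^0 .
\end{cases}
\end{equation}
It has a unique solution in $C([0,T];H^2)\cap C^1([0,T];L^2)$, see \cite[Section X.12]{RS2}. The \emph{response map} of $\cS$ assigns to the pulse the total current
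\[
\Lambda^T_{\cS}(\epsilon A)(t):=\la\Phi(t),(P+N\epsilon A(t))\Phi(t)\ra\in\R^3,\qquad 0<t<T .
\]
Our inverse problem is to decide whether $\Lambda_\cS^T$ determines $N$, $v$ and $w$. The state $\Psi^0$ is not known. A translation of the system does not change $\Lambda^T_\cS$, so $v$ can be found at best up to a translation.

Equation \eqref{IVP} is the standard model of matter driven by light in the dipole approximation, with electric field $\epsilon A'(t)$. The current is the rate of change of the dipole moment. Its Taylor coefficients in $\epsilon$ are the time domain versions of the linear and non-linear susceptibilities measured in spectroscopy \cite{Mukamel}. Neither the input nor the output has any spatial resolution. Structural information is nevertheless extracted from such signals in high harmonic imaging \cite{Itatani}, by means of approximate models.

The uniqueness question is known in quantum control as Hamiltonian identification. Le Bris, Mirrahimi, Rabitz and Turinici \cite{LMRT} proved uniqueness from measurements of level populations, under hypotheses of controllability and of non-degeneracy of the transitions. Burgarth and Yuasa \cite{BY} identified controllable finite dimensional systems up to unitary equivalence. These results do not cover \eqref{H}. The known uniqueness theorems for Schr\"odinger operators use much richer data. Baudouin and Puel \cite{BP} use the normal derivative of a one-particle wave function on a part of a boundary, and Enss and Weder \cite{EW} use the $N$-body scattering operator at high velocities. The theorems of Hohenberg--Kohn \cite{HK} and Runge--Gross \cite{RG} start from the density at every point and take $w$ as known. Moreover the Taylor expansion in time behind \cite{RG} breaks down for Coulomb potentials \cite{FLLS}. To our knowledge, uniqueness from the dipole response has been open for general $v$, even when $N=1$.

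There is also related work on non-linear wave equations. Kurylev, Lassas and Uhlmann \cite{KLU} used higher order terms in the amplitude of the source to solve a problem that is open in the linear case. Tzou \cite{Tzou} and Nursultanov, Oksanen and Tzou \cite{NOT} reduced the observations to one point, but their sources still range over all functions on an open set. A related method is that of Nakamura and Vashisth \cite{NV} for a quasilinear wave equation. They expand the response in $\epsilon$, polarize it using controls with a time delay, and pass to stationary equations by the Laplace transform.

In a gas the orientation of a molecule cannot be prescribed, so we also allow averaged data.

\begin{definition}
For $R\in O(3)$, let $\cS^R$ be the system obtained by composing $v$, $w$ and each variable of $\Psi^0$ with $R^{-1}$. For a closed subgroup $G\subset O(3)$ with normalized Haar measure $dR$, put $\Lambda^T_{\cS,G}:=\int_G\Lambda^T_{\cS^R}\,dR$.
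\end{definition}

The main cases are $G=\{\mathrm{Id}\}$ and $G=SO(3)$.

\begin{theorem}\label{main}
Let $T>0$, let $G\subset O(3)$ be a closed subgroup, and let $\cS_i=(N_i,v_i,w_i,\Psi_i^0)$, $i=1,2$, be systems with $G$-invariant interactions $w_i$. Assume that
\begin{equation}\label{hyp}
\Lambda^T_{\cS_1,G}(\epsilon A)(t)-\Lambda^T_{\cS_2,G}(\epsilon A)(t)=O(\epsilon^m)\quad\text{as }\epsilon\to0
\end{equation}
for every $m\in\mathbb N$, every pulse $A$ and every $t\in(0,T)$. Then $N_1=N_2=:N$, and there are $R\in G$ and $c\in\R^3$ such that
\[
v_2(y)=v_1(Ry+c)\quad\text{for a.e. }y\in\R^3 .
\]
If $N\ge2$, then $w_1=w_2$. If $G=\{\mathrm{Id}\}$, then also $\rho_2=\rho_1(\cdot+c)$.
\end{theorem}

The freedom in $R$ and $c$ cannot be removed. Some hypothesis on $v$ is needed in order to see $w$. Indeed, for a quadratic $v$ the centre of mass decouples and the response is independent of $w$, which is the generalized Kohn theorem \cite{Kohn,Dobson}.

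\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] If two molecules \eqref{molecule}, each in some bound state, satisfy \eqref{hyp} with $G=SO(3)$, then they have the same number of electrons, and a proper rigid motion carries the nuclei of one onto those of the other and preserves the charges.
\item[(ii)] Let $\cS$ be a system with $G$-invariant interaction, and suppose that $v(-y)$ is not of the form $v(Ry+c)$ with $R\in G$. Then $\Lambda^T_{\cS,G}$ has a non-zero Taylor coefficient of some even order $m\ge2$.
\end{itemize}
\end{corollary}

By (ii), every chiral molecule has a non-zero averaged response of even order, an effect of the kind predicted in \cite{Giordmaine}. The proof also shows that the coefficients of odd order never distinguish $v(y)$ from $v(-y)$. Hence Theorem \ref{main} is false for the linear response alone.

\begin{remark}
The theorem is proved in two stages. We first find $N$ and $v$, by an argument in which $w$ drops out. We then use $v$ as a tool to manipulate the particles and find $w$. All orders in $\epsilon$ and arbitrarily high frequencies are used, and we make no claim about stability.
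\end{remark}

The main obstacle is that a uniform field couples only to the centre of mass. To overcome it we proceed as follows. The Laplace transform, as in \cite{NV}, turns the $\epsilon$-expansion into a chain of elliptic equations, and this shows that the expansion converges for \emph{all} $\epsilon$ when the pulse is Gevrey. So weak fields determine the response to strong ones. Strong pulses with delays move $v$ along any step path, and averaging over paths replaces $v$ by smooth potentials. A polarization with respect to these potentials, differentiated in the delay, gives products of their gradients. Only one time derivative is taken at each step, which is why Coulomb singularities do no harm.

Several other ingredients are borrowed. The moving frame and the averaged potential are those of Kramers and Henneberger \cite{Henneberger}, and identity \eqref{polar} is a form of the $f$-sum rule. The limit in Lemma \ref{limits}(a) comes from Duca and Nersesyan \cite{DN}, and the use of dilations to speed up the free evolution comes from Beauchard and Pozzoli \cite{BPo}. The recovery of a function up to translation from its correlations goes back to Adler and Konheim \cite{AK}.

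Section 2 sets up the $\epsilon$-expansion and passes from weak to strong pulses. Section 3 contains the proofs of Theorem \ref{main} and Corollary \ref{cor}. Appendices A--C contain the convergence estimate, some limits of propagators, and a lemma on products.

\section{$\epsilon$-expansion of the solution to the IVP}

Multiplying $\Phi$ by a unimodular function of $t$ does not change the current. We may therefore replace \eqref{IVP} by
\begin{equation}\label{IVP2}
i\partial_t\Phi=(H-E+\epsilon A(t)\cdot P)\Phi,\qquad\Phi(0)=\Psi^0 .
\end{equation}
Inserting $\Phi=\sum_{m\ge0}\epsilon^m\Phi_m$ gives $\Phi_0=\Psi^0$ and
\begin{equation}\label{hier}
(i\partial_t+E-H)\Phi_m=A(t)\cdot P\Phi_{m-1},\qquad \Phi_m=0\ \text{ for }t\le0,\qquad m\ge1 .
\end{equation}
By induction, $\Phi_m\in C^\infty(\R;H^2)$ and each of its time derivatives is bounded in $H^2$. Indeed, the right side of \eqref{hier} is then in $C_c^\infty((0,T);L^2)$. Duhamel's formula bounds all time derivatives of $\Phi_m$ in $L^2$, and the equation bounds them in $H^2$.

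Write the Laplace transform as $\widehat F(z)=\int_0^\infty e^{izt}F(t)\,dt$. For $\operatorname{Im}z>0$, \eqref{hier} becomes the chain of stationary equations
\begin{equation}\label{chain}
\begin{aligned}
(z+E-H)\widehat\Phi_1(z)&=\widehat A(z)\cdot P\Psi^0,\\
(z+E-H)\widehat\Phi_m(z)&=\frac1{2\pi}\int_\R\widehat A(\omega')\cdot P\widehat\Phi_{m-1}(z-\omega')\,d\omega',\qquad m\ge2 .
\end{aligned}
\end{equation}

We say that a compactly supported function $A$ is \emph{Gevrey} if $\|A^{(k)}\|_\infty\le C^{k+1}(k!)^{4/3}$ for some $C$ and all $k$. Since $4/3>1$, every interval supports a non-negative Gevrey function with integral one. The following theorem is derived from \eqref{chain} in Appendix A.

\begin{theorem}\label{entire}
For each Gevrey pulse $A$ there is $C>0$ such that
\[
\sup_{0\le t\le T}\big(\|\Phi_m(t)\|_{H^2}+\|\partial_t\Phi_m(t)\|_{L^2}\big)\le C^mm^{-m/4},\qquad m\ge1 .
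\]
The same constant serves for all the rotated systems $\cS^R$.
\end{theorem}

So for a Gevrey pulse the series $\sum\epsilon^m\Phi_m$ converges for every $\epsilon$, and for real $\epsilon$ it is the solution of \eqref{IVP2}. Consequently
\[
\Lambda_\cS^T(\epsilon A)(t)=N\epsilon A(t)+\sum_{m,m'\ge0}\epsilon^{m+m'}\la\Phi_m(t),P\Phi_{m'}(t)\ra
\]
extends to an entire function of $\epsilon$, and so does its average over $G$. Thus \eqref{hyp} implies
\begin{equation}\label{strong}
\Lambda^T_{\cS_1,G}(A)=\Lambda^T_{\cS_2,G}(A)\quad\text{for every Gevrey pulse $A$, of any size.}
\end{equation}

\section{Proof of Theorem \ref{main}}

\subsection{Controls with delay}

We treat both systems and all their orientations together. Let $I:=\{1,2\}\times G$, and attach to $\alpha=(i,R)\in I$ the system $\cS_i^R$. Let $\sigma$ be the signed measure on $I$ that equals $dR$ on $\{1\}\times G$ and $-dR$ on $\{2\}\times G$.

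States, potentials and operators are now measurable families indexed by $\alpha$, and we usually omit the index. Operations and limits are understood for each $\alpha$. A \emph{state} is a family $\Psi$ of unit vectors. It is \emph{regular} if $\sup_\alpha\|\Psi_\alpha\|_{H^2}<\infty$. For an operator $B$ put
\[
\DD(B;\Psi):=\int_I\la\Psi_\alpha,B_\alpha\Psi_\alpha\ra\,d\sigma(\alpha),
\]
which is the difference between the averaged expectations in the two systems.

Let $g$ be the standard Gaussian density on $\R^3$. For $a\in\R^3$ define
\[
v_a:=v(\cdot+a),\qquad\varphi_a:=v_a*g,\qquad H_a:=L+W+v_a^\sharp,\qquad H_\infty:=L+W .
\]
By \eqref{class}, $\varphi_a$ and all its derivatives are in $C_0$, and $\nabla\varphi_a\in L^2$. We have $e^{ia\cdot P}He^{-ia\cdot P}=H_a$. For $\Theta\in H^2$, differentiate the expectations of $H_\infty$ and of $v_a^\sharp$ in $e^{ic\cdot P}\Theta$ with respect to $c$ at $c=0$. Since $H_\infty$ commutes with translations, this gives
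\begin{equation}\label{force}
2\re\la H_a\Theta,iP\Theta\ra=2\re\la v_a^\sharp\Theta,iP\Theta\ra=-\nabla_a\la\Theta,v_a^\sharp\Theta\ra .
\end{equation}

\begin{definition}
Let $S>0$. A state $\Psi$ is \emph{$S$-matched} if
\begin{equation}\label{matched}
\DD\big(\varphi_a^\sharp;\ e^{-it_rH_{a_r}}\cdots e^{-it_1H_{a_1}}\Psi\big)=0
\end{equation}
for all $r\ge0$, all $a,a_1,\dots,a_r\in\R^3$ and all $t_k>0$ with $t_1+\dots+t_r<S$. It is \emph{matched} if it is $S$-matched for some $S>0$. A unitary operator $U$ \emph{costs at most} $t\ge0$ if, for every $S>t$, it maps $S$-matched states to $(S-t)$-matched states. If $t=0$ we call $U$ \emph{admissible}.
\end{definition}

\begin{lemma}\label{start}
The initial state $\Psi^0$ is regular and $T$-matched.
\end{lemma}

\begin{proof}
Regularity is clear. Take $a_k$ and $t_k$ as in the definition with $S=T$. Put $a_0=0$ and $a_{r+1}=a$, and introduce the delays $s_1=0$, $s_{k+1}=s_k+t_k$. Choose a Gevrey function $\eta\ge0$ supported in $(0,1)$ with integral one. For small $\delta>0$,
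\[
A_\delta(t):=\sum_{k=1}^{r+1}(a_k-a_{k-1})\,\frac1\delta\,\eta\Big(\frac{t-s_k}\delta\Big)
\]
is a Gevrey pulse, and $\|A_\delta\|_{L^1}$ is bounded independently of $\delta$. Let $b$ be the step function that equals $a_k$ on $[s_k,s_{k+1})$ for $k\le r$ and equals $a$ on $[s_{r+1},T)$. The path $b_\delta(t):=\int_0^tA_\delta$ agrees with $b$ outside a set of measure at most $(r+1)\delta$.

Let $\Phi_\delta$ solve \eqref{IVP2} with $\epsilon A=A_\delta$. By \eqref{force} and \eqref{class},
\[
\Big|\frac d{dt}\la\Phi_\delta,H\Phi_\delta\ra\Big|=\big|A_\delta\cdot2\re\la v^\sharp\Phi_\delta,iP\Phi_\delta\ra\big|\le C|A_\delta|\,\|\Phi_\delta\|_{H^1}^2 .
\]
The form norm of $H$ is equivalent to the $H^1$ norm. Gronwall's inequality therefore bounds $\|\Phi_\delta(t)\|_{H^1}$ uniformly in $\delta$, $t$ and $\alpha$.

The function $\Theta_\delta:=e^{-iEt}e^{ib_\delta\cdot P}\Phi_\delta$ solves $i\partial_t\Theta_\delta=H_{b_\delta(t)}\Theta_\delta$. Let $\Theta$ solve $i\partial_t\Theta=H_{b(t)}\Theta$ with $\Theta(0)=\Psi^0$. All $H_a$ have domain $H^2$, so $\Theta$ is continuous and bounded in $H^2$, uniformly in $\alpha$. Duhamel's formula gives
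\[
\|\Theta_\delta(t)-\Theta(t)\|_{L^2}\le\int_0^T\|(v_{b_\delta(s)}-v_{b(s)})^\sharp\,\Theta(s)\|_{L^2}\,ds\le C\delta .
\]
Together with the $H^1$ bound, this shows that $\la\Phi_\delta,P\Phi_\delta\ra=\la\Theta_\delta,P\Theta_\delta\ra$ tends to $\la\Theta,P\Theta\ra$ uniformly in $\alpha$.

If $s_{r+1}<t<T$, then $A_\delta(t)=0$ for small $\delta$, and \eqref{strong} yields $\DD(P;\Theta(t))=0$. Take the right derivative at $t=s_{r+1}$ and use \eqref{force}. The state $\Theta(s_{r+1})$ does not depend on $a$, and we obtain
\[
\nabla_a\DD(v_a^\sharp;\Theta(s_{r+1}))=0,\qquad a\in\R^3 .
\]
The function being differentiated tends to $0$ as $|a|\to\infty$, by (B1) in Appendix B. Hence it vanishes identically. Convolution with $g$ in the variable $a$ gives \eqref{matched}.
\end{proof}

The operator $\varphi_a^\sharp$ in \eqref{matched} is bounded, so from now on convergence in $L^2$ is enough. We will use three rules.
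\begin{itemize}
\item[(R1)] The operator $e^{-itH_a}$ costs at most $t$, and costs add under composition.
\item[(R2)] If $U_n$ costs at most $t_n$, $t_n\to t$, and $U_n$ converges strongly to a unitary $U$, then $U$ costs at most $t$.
\item[(R3)] Let $U(\theta)=\sum_m\theta^mU_m$ be unitary for real $\theta$, with $\sup_\alpha\|U_m\|\le C^m/m!$. If $U(\theta)$ costs at most $t$ for $0\le\theta\le1$, then it does so for all $\theta\in\R$.
\end{itemize}
Rule (R1) is immediate from the definition, and (R2) follows by dominated convergence. For (R3), note that the left side of \eqref{matched}, with $U(\theta)\Psi$ in place of $\Psi$, is an everywhere convergent power series in $\theta$.

Let $Y:=I\times\R^3$. A family of potentials is the same thing as a function on $Y$.

\begin{definition}
A real continuous function $\chi$ on $Y$ is a \emph{control} if $e^{i\theta\chi^\sharp}$ is admissible for all $\theta\in\R$. A real bounded continuous function $\psi$ on $Y$ is an \emph{observable} if $\DD(\psi^\sharp;\Psi)=0$ for every regular matched state $\Psi$.
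\end{definition}

Controls and observables form linear spaces. A continuous function is a control if it is a pointwise limit of a sequence of controls, by (R2). It is an observable if it is a pointwise limit of a uniformly bounded sequence of observables.

\begin{lemma}\label{first}
The operator $e^{-itH_\infty}$ costs at most $t$. Each $\varphi_a$ is both a control and an observable.
\end{lemma}

\begin{proof}
The case $r=0$ of \eqref{matched} says that $\varphi_a$ is an observable. Let $\mathcal U$ be the set of real potentials $u\in L^2+C_0$ such that $e^{-it(H_\infty+u^\sharp)}$ costs at most $t$ for every $t\ge0$. It contains every $v_a$. It is convex, by (R1), (R2) and Trotter's formula (B3). By (B2) and (R2), it is closed under strong convergence of $u^\sharp:H^2\to L^2$.

Letting $|a|\to\infty$ shows that $0\in\mathcal U$. Riemann sums for $\varphi_a=\int v_{a+y}\,g(y)\,dy$ show that $\varphi_a\in\mathcal U$. Hence $\theta\varphi_a\in\mathcal U$ for $0\le\theta\le1$. Since $\varphi_a^\sharp$ is bounded, the Dyson series and (R3) extend this to all $\theta\in\R$. In particular $e^{-i(tH_\infty-\theta\varphi_a^\sharp)}$ costs at most $t$ for all $t>0$ and $\theta\in\R$. As $t\to0$ it converges strongly to $e^{i\theta\varphi_a^\sharp}$, by (B2).
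\end{proof}

\subsection{Proof of the uniqueness for $N$ and $v$}

Let $\mathcal B$ be the space of real functions on $Y$ whose derivatives of all orders in $y\in\R^3$ are bounded and continuous on $Y$. Write $\Gamma(\chi,\psi):=\nabla_y\chi\cdot\nabla_y\psi$.

\begin{lemma}\label{gamma}
Let $\chi,\psi\in\mathcal B$, and let $\chi$ be a control. If $\psi$ is an observable, so is $\Gamma(\chi,\psi)$. If $\psi$ is a control, so is $\Gamma(\chi,\psi)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be regular and matched. Apply the controls $\pm\chi$ and observe after a delay $s$, that is consider $\Psi^\pm_s:=e^{-isH_\infty}e^{\pm i\chi^\sharp}\Psi$. For small $s\ge0$ these states are matched and bounded in $H^2$, uniformly in $s$ and $\alpha$. Since $W$ commutes with $\psi^\sharp$,
\[
\partial_s\big|_{s=0}\la\Psi_s^\pm,\psi^\sharp\Psi_s^\pm\ra=\sum_j\re\big\la\Psi,\nabla\psi(x_j)\cdot\big(p_j\pm\nabla\chi(x_j)\big)\Psi\big\ra .
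\]
Subtracting the two identities and integrating over $I$, we get
\begin{equation}\label{polar}
\partial_s\big|_{s=0}\big[\DD(\psi^\sharp;\Psi_s^+)-\DD(\psi^\sharp;\Psi_s^-)\big]=2\,\DD(\Gamma(\chi,\psi)^\sharp;\Psi).
\end{equation}
If $\psi$ is an observable, the left side is zero. This proves the first claim.

By Lemma \ref{limits}(a), (R1) and (R2), the operator $e^{-i\theta\Gamma(\chi,\chi)^\sharp}$ is admissible for $\theta\ge0$. By (R3) it is admissible for all real $\theta$. So $\Gamma(\chi,\chi)$ is a control whenever $\chi\in\mathcal B$ is one. The second claim follows from $4\Gamma(\chi,\psi)=\Gamma(\chi+\psi,\chi+\psi)-\Gamma(\chi-\psi,\chi-\psi)$.
\end{proof}

Let $\mathcal L\subset C_0(Y)$ be the closed linear span of the functions $\varphi_a$ and
\begin{equation}\label{words}
\Gamma\big(\varphi_{a_r},\Gamma(\varphi_{a_{r-1}},\dots\Gamma(\varphi_{a_2},\varphi_{a_1})\dots)\big),\qquad r\ge2 .
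\end{equation}
By Lemmas \ref{first} and \ref{gamma}, every element of $\mathcal L$ is both a control and an observable. Lemma \ref{products} in Appendix C shows that $\mathcal L$ contains all products $\varphi_{a_1}\cdots\varphi_{a_r}$, $r\ge1$.

Let $\nu_i$ be the measure $\rho_i(R^{-1}y)\,dR\,dy$ on $Y_i:=\{i\}\times G\times\R^3$. Its total mass is $N_i$. Testing the products in the state $\Psi^0$, which Lemma \ref{start} allows, gives the integral identity
\begin{equation}\label{identity}
\int_{Y_1}\varphi_{a_1}\cdots\varphi_{a_r}\,d\nu_1=\int_{Y_2}\varphi_{a_1}\cdots\varphi_{a_r}\,d\nu_2,\qquad r\ge1 .
\end{equation}

Let $C$ bound $|\varphi_0|$. Consider the compact metrizable space $Z:=[-C,C]^{\mathbb Q^3}$ and the continuous map
\[
\iota:Y\to Z,\qquad\iota(i,R,y):=\big(\varphi_a(i,R,y)\big)_{a\in\mathbb Q^3}=\big((v_i*g)(R^{-1}(y+a))\big)_{a\in\mathbb Q^3}.
\]
Convolution with $g$ is injective and $v_i\neq0$, so $\iota$ never takes the value $0$. By \eqref{identity}, the measures $\iota_*\nu_1$ and $\iota_*\nu_2$ agree on polynomials without constant term. By the Stone--Weierstrass theorem they agree on all continuous functions vanishing at $0$. Neither measure charges $0$, so they are equal. Comparing total masses gives $N_1=N_2$.

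The $\sigma$-compact sets $\iota(Y_1)$ and $\iota(Y_2)$ both carry this common measure, so they intersect. Thus there are $R_i\in G$ and $y_i\in\R^3$ with
\[
(v_1*g)(R_1^{-1}(y_1+a))=(v_2*g)(R_2^{-1}(y_2+a))
\]
for all rational $a$, and by continuity for all $a\in\R^3$. Since $g$ is radial and convolution with $g$ is injective, we conclude that $v_2(y)=v_1(Ry+c)$ with $R=R_1^{-1}R_2$ and $c=R_1^{-1}(y_1-y_2)$.

\subsection{Proof of the uniqueness for $w$}

Moving a system by a translation or by an element of $G$ changes neither its averaged response nor its interaction. We may therefore assume that $v_1=v_2$. We may also assume that the origin is the centre of the smallest closed ball containing the compact set on which $|v_1*g|$ is maximal. Everything proved so far applies to the systems normalized in this way.

\begin{lemma}\label{all}
Every real continuous function $f(y)$ that does not depend on $\alpha$ is a control. If it is bounded, it is also an observable.
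\end{lemma}

\begin{proof}
The value $\iota(\alpha,y)$ determines the function $a\mapsto|\varphi_a(\alpha,y)|$. By our normalization, the smallest ball containing the maximum set of this function has centre $-y$. So $y$ is constant on the fibres of $\iota$.

The functions $\varphi_a$ have no common zero. By the Stone--Weierstrass theorem, the closed algebra they generate consists of all elements of $C_0(Y)$ that are constant on the fibres of $\iota$. This algebra lies in $\mathcal L$, so $f\in\mathcal L$ when $f\in C_0(\R^3)$. The general case follows by cutting off $f$ and taking pointwise limits.
\end{proof}

For $G=\{\mathrm{Id}\}$, testing these observables in $\Psi^0$ gives the assertion of Theorem \ref{main} about the densities.

For $\lambda>0$ and $\beta\in\R$ define the unitary operators
\begin{equation}\label{DM}
D_\lambda\Psi(x):=\lambda^{-3N/2}\Psi(x/\lambda),\qquad M_\beta\Psi(x):=e^{i\beta|x|^2/2}\Psi(x).
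\end{equation}

\begin{lemma}\label{free}
The operators $D_\lambda$, $\lambda>0$, and $e^{-itL}$, $t\in\R$, are admissible.
\end{lemma}

\begin{proof}
Each $M_\beta$ is admissible by Lemma \ref{all}. We use (R1), (R2) and Lemma \ref{limits}. Part (b) of that lemma gives the claim for $D_\lambda$, and then part (c) gives it for $e^{-itL}$ with $t>0$. By part (d), $e^{itL}$ is a scalar multiple of $M_{-1/t}(e^{-itL}M_{-1/t})^5$, so it is admissible too.
\end{proof}

We now isolate $W$ by comparing the evolutions under $H_\infty=L+W$ and under $L$. Let $N\ge2$. Fix $a\in\R^3\setminus\{0\}$, let $t>0$, and put $k:=a/t$. Define
\[
U_j:=e^{itL}e^{ik\cdot x_j}e^{-itL}=e^{ik\cdot a/2}\,e^{ik\cdot x_j}e^{ia\cdot p_j},\qquad U:=\sum_jU_j .
\]
Let $B$ be either $(U+U^*)/2$ or $(U-U^*)/(2i)$. Then $B=e^{itL}f^\sharp e^{-itL}$ with $f(y)=\cos(k\cdot y)$ or $\sin(k\cdot y)$, and $B$ is bounded on $H^2$. By Lemmas \ref{all} and \ref{free}, $e^{i\theta B}$ is admissible, and $\DD(B;\cdot)$ vanishes on regular matched states.

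Let $\Psi$ be regular and matched. For $\theta\in\R$ and small delays $s\ge0$ we obtain
\[
\DD\big(B;e^{-isH_\infty}e^{i\theta B}\Psi\big)=0=\DD\big(B;e^{-isL}e^{i\theta B}\Psi\big).
\]
Differentiating both identities at $s=0$ and subtracting gives $\DD(i[W,B];e^{i\theta B}\Psi)=0$. The operator $[W,B]$ is bounded from $H^2$ to $L^2$, so we may differentiate at $\theta=0$ and get $\DD([B,[W,B]];\Psi)=0$. Adding the results for the two choices of $B$ yields
\begin{equation}\label{double}
\sum_{j,l}\DD\big([U_j^*,[W,U_l]]+[U_j,[W,U_l^*]];\Psi\big)=0 .
\end{equation}

Keep $a$ fixed and let $t\to0$, so that $|k|\to\infty$. For $j\ne l$, the expectation of each double commutator is a sum of integrals $\int e^{\pm ik\cdot(x_j-x_l)}F(x)\,dx$ multiplied by unimodular constants. Here $F$ is independent of $k$ and bounded in $L^1(\R^{3N})$ uniformly in $\alpha$, because $\Psi$ is regular. These terms tend to zero by the Riemann--Lebesgue lemma and dominated convergence in $\alpha$.

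For $j=l$ both double commutators equal
\[
U_j^*WU_j+U_jWU_j^*-2W=\sum_{n\ne j}\big(w(x_j-x_n+a)+w(x_j-x_n-a)-2w(x_j-x_n)\big),
\]
which does not depend on $k$. Since $w$ is even, the limit of \eqref{double} says that
\[
u(a):=\DD\Big(\sum_{j\ne n}w(x_j-x_n+a);\Psi\Big)
\]
satisfies $u(a)=u(0)$. By (B1), $u(a)\to0$ as $|a|\to\infty$. Hence $u\equiv0$.

Apply this to $\Psi=D_\lambda\Psi^0$, which is regular and matched by Lemma \ref{free}. Since each $w_i$ is $G$-invariant, the result is
\[
\int w_1(\lambda y+a)\,h_1(y)\,dy=\int w_2(\lambda y+a)\,h_2(y)\,dy,\qquad a\in\R^3,\ \lambda>0 .
\]
Here $h_i\ge0$ is the sum over $j\ne n$ of the probability densities of $x_j-x_n$ in the state $\Psi_i^0$, averaged over $G$. In particular $\int h_i=N(N-1)$.

Multiply by $f(a)$ with $f\in C_c(\R^3)$ and integrate in $a$. The functions $y\mapsto\int w_i(y+a)f(a)\,da$ are bounded and continuous, so letting $\lambda\to0$ gives
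\[
N(N-1)\int(w_1-w_2)f\,da=0 .
\]
Therefore $w_1=w_2$, and Theorem \ref{main} is proved.\qed

\subsection{Proof of Corollary \ref{cor}}

Part (i) follows from Theorem \ref{main}, because $\Delta v=4\pi\sum_kZ_k\delta_{y_k}$.

For (ii), let $\cS^-:=\cS^{-\mathrm{Id}}$. The substitution $x\mapsto-x$ in \eqref{IVP} gives
\[
\Lambda^T_{\cS^-,G}(\epsilon A)=-\Lambda^T_{\cS,G}(-\epsilon A).
\]
So the coefficients of odd order of the two systems agree, and those of even order have opposite signs.

The coefficient of order zero vanishes. Indeed, $\Psi^0$ is stationary, so $\sum_j\re\la\Psi^0,\nabla f(x_j)\cdot p_j\Psi^0\ra=0$ for real $f\in C_c^\infty(\R^3)$. Letting $\nabla f$ tend boundedly to a constant vector gives $\la\Psi^0,P\Psi^0\ra=0$.

If all coefficients of even order $m\ge2$ vanished, then $\cS$ and $\cS^-$ would satisfy \eqref{hyp}. Theorem \ref{main} would give $v(-y)=v(Ry+c)$ with $R\in G$, contrary to the assumption.\qed

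\appendix

\section{}

In this appendix we prove Theorem \ref{entire}. Each equation of \eqref{chain} loses half a power of the frequency. We pay for these losses with a decreasing scale of weights, as in the abstract Cauchy--Kovalevskaya theorem, and we let the Laplace parameter grow with the order.

Integration by parts gives $|z|^k|\widehat A(z)|\le C^{k+1}(k!)^{4/3}$ for $\operatorname{Im}z\ge0$. Optimizing in $k$ yields $|\widehat A(z)|\le Ce^{-c|z|^{3/4}}$ for some $c>0$. Since $2/3<3/4$,
\begin{equation}\label{Ahat}
\sup_{\tau\ge0}\int_\R|\widehat A(\omega+i\tau)|\,e^{2|\omega|^{2/3}}\,d\omega<\infty .
\end{equation}
Choose $C_1$ with $H-E+C_1\ge1$. The norm $\|(H-E+C_1)^{1/2}\cdot\|_{L^2}$ is equivalent to the $H^1$ norm. For $z=\omega+i\tau$ with $\tau\ge1$, the spectral theorem gives
\[
\|(z+E-H)^{-1}\|_{L^2\to H^1}\le C\sup_{\mu\in\R}\frac{(1+|\omega|+|\mu-\omega|)^{1/2}}{\tau+|\mu-\omega|}\le C\,\frac{(\tau+|\omega|)^{1/2}}{\tau}.
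\]
Fix $m\ge1$ and take $\tau=m$. Since $|\omega|^{1/2}e^{-|\omega|^{2/3}/m}\le Cm^{3/4}$, we have
\begin{equation}\label{res}
\|(\omega+im+E-H)^{-1}\|_{L^2\to H^1}\le Cm^{-1/4}e^{|\omega|^{2/3}/m}.
\end{equation}

For $1\le j\le m$ put
\[
n_j:=\int_\R\|\widehat\Phi_j(\omega+im)\|_{H^1}\,e^{(2-j/m)|\omega|^{2/3}}\,d\omega .
\]
The first equation of \eqref{chain}, together with \eqref{Ahat} and \eqref{res}, gives $n_1\le Cm^{-1/4}$. In the second equation use $|\omega|^{2/3}\le|\omega'|^{2/3}+|\omega-\omega'|^{2/3}$ and Fubini's theorem. This gives $n_j\le Cm^{-1/4}n_{j-1}$ for $2\le j\le m$, with $C$ independent of $j$ and $m$. Hence $n_m\le C^mm^{-m/4}$.

On the line $z=\omega+im$ we have $|e^{-izt}|\le e^{mT}$ for $0\le t\le T$, and $1+|z|\le Cme^{|\omega|^{2/3}}$. The inversion formula $\Phi_m(t)=(2\pi)^{-1}\int e^{-izt}\widehat\Phi_m(z)\,d\omega$ therefore gives, with a larger $C$,
\[
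\|\Phi_m(t)\|_{H^1}+\|\partial_t\Phi_m(t)\|_{H^1}\le C^mm^{-m/4},\qquad0\le t\le T .
\]
The bound in $H^2$ now follows from \eqref{hier}. All the constants are unchanged when the system is rotated.\qed

\section{}

Here we record the facts about propagators that were used in Section 3. The first three are standard.

\begin{itemize}
\item[(B1)] Let $u\in L^2(\R^3)+C_0(\R^3)$ be real. Multiplication by $u(x_j)$ or by $u(x_j-x_l)$ maps $H^2$ to $L^2$ with norm at most $C\|u\|_{L^2+C_0}$, and it has relative bound zero with respect to $L$ \cite[Section X.2]{RS2}. So $L$ plus a finite sum of such terms is self-adjoint on $H^2$ and bounded below. Its graph norm and form norm are equivalent to the $H^2$ and $H^1$ norms. Since $C_c$ is dense in $L^2+C_0$, translation is continuous in this space, and the multiplication operators given by $u(\cdot+a)$ tend to zero strongly from $H^2$ to $L^2$ as $|a|\to\infty$.
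\item[(B2)] Let $B_n$ and $B$ be self-adjoint, with $H^2$ as a common core. If $B_n\Psi\to B\Psi$ for all $\Psi\in H^2$, then $e^{-iB_n}\to e^{-iB}$ strongly \cite[Theorems VIII.21 and VIII.25]{RS1}.
\item[(B3)] If $B$, $B'$ and $B+B'$ are self-adjoint on $H^2$, then $(e^{-iB/n}e^{-iB'/n})^n\to e^{-i(B+B')}$ strongly \cite[Theorem VIII.30]{RS1}.
\end{itemize}
Fact (B1) applies to $v$, because $v*g\in C_0$ and $v-v*g\in L^2$.

\begin{lemma}\label{limits}
With the notation \eqref{DM}, the following hold, all limits being strong.
\begin{itemize}
\item[(a)] If $\chi$ is real, smooth and bounded with all its derivatives, and $c\in\R$, then
\[
\lim_{s\downarrow0}e^{ic\chi^\sharp/\sqrt s}\,e^{-isH_\infty}\,e^{-ic\chi^\sharp/\sqrt s}=e^{-ic^2(|\nabla\chi|^2)^\sharp/2}.
\]
\item[(b)] If $\lambda>0$ and $\beta=(\lambda-1)/s$, then $\lim_{s\downarrow0}M_{-\beta/\lambda}\,e^{-isH_\infty}M_\beta=D_\lambda$.
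\item[(c)] If $t>0$, then $\lim_{\lambda\downarrow0}D_{1/\lambda}\,e^{-i\lambda^2tH_\infty}D_\lambda=e^{-itL}$.
\item[(d)] If $t>0$, then $(e^{-itL}M_{-1/t})^6$ is a scalar.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The operator on the left is $e^{-iB_s}$, where
\[
B_s=sH_\infty-\frac{c\sqrt s}2\sum_j\big(p_j\cdot\nabla\chi(x_j)+\nabla\chi(x_j)\cdot p_j\big)+\frac{c^2}2(|\nabla\chi|^2)^\sharp
\]
has domain $H^2$. Now apply (B2).

(b) For $1+\beta r>0$ the free propagator satisfies the pseudo-conformal identity
\[
e^{-irL}M_\beta=M_{\beta/(1+\beta r)}\,D_{1+\beta r}\,e^{-irL/(1+\beta r)} .
\]
It is verified on Schwartz functions by differentiating in $r$. For $r=s$ it gives $M_{-\beta/\lambda}e^{-isL}M_\beta=D_\lambda e^{-isL/\lambda}$, which tends to $D_\lambda$.

For $0\le r\le s$ the number $1+\beta r$ lies between $1$ and $\lambda$. Since $W$ commutes with the quadratic phases, the identity and (B1) give, for Schwartz functions $\Psi$,
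\[
\|(e^{-isH_\infty}-e^{-isL})M_\beta\Psi\|_{L^2}\le\int_0^s\|We^{-irL}M_\beta\Psi\|_{L^2}\,dr\le C_\lambda\,s\,\|\Psi\|_{H^2}.
\]
The claim follows by density.

(c) The operator on the left is $e^{-it(L+W_\lambda)}$, where $W_\lambda$ is formed from $\lambda^2w(\lambda\,\cdot)$. Write $w=w'+w''$ with $w'\in L^2$ and $w''\in C_0$. Then
\[
\|\lambda^2w(\lambda\,\cdot)\|_{L^2+C_0}\le\lambda^{1/2}\|w'\|_{L^2}+\lambda^2\|w''\|_\infty\to0,
\]
and (B1) and (B2) apply.

(d) Conjugation by $e^{-itL}M_{-1/t}$ acts on each pair $(x_j,tp_j)$ by the matrix $\left(\begin{smallmatrix}0&1\\-1&1\end{smallmatrix}\right)$, whose sixth power is the identity. So $(e^{-itL}M_{-1/t})^6$ commutes with all translations and modulations of $L^2(\R^{3N})$. These act irreducibly, and the operator acts trivially on $\mathbb C^q$. Hence it is a scalar.
\end{proof}

\section{}

It remains to pass from the nested gradients \eqref{words} to ordinary products.

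\begin{lemma}\label{products}
The space $\mathcal L$ contains $\varphi_{a_1}\cdots\varphi_{a_r}$ for all $r\ge1$ and $a_1,\dots,a_r\in\R^3$.
\end{lemma}

\begin{proof}
Let $r\ge2$, and let $\nu$ be a finite signed measure on $Y$ that annihilates $\mathcal L$. By the Hahn--Banach theorem it suffices to show that
\[
F(a_1,\dots,a_r):=\int_Y\varphi_{a_1}\cdots\varphi_{a_r}\,d\nu
\]
vanishes. This function is smooth and bounded. By dominated convergence, it and all its derivatives tend to zero when one $a_k$ tends to infinity and the others stay fixed.

On the product $\varphi_{a_1}\cdots\varphi_{a_{k-1}}$, the operator $\nabla_y$ acts as $\nabla_{a_1}+\dots+\nabla_{a_{k-1}}$. By induction on $r$, the function \eqref{words} therefore equals $Q(\nabla_a)(\varphi_{a_1}\cdots\varphi_{a_r})$, where
\[
Q(\xi):=\prod_{k=2}^r\xi_k\cdot(\xi_1+\dots+\xi_{k-1}).
\]
Hence $Q(\nabla_a)F=0$.

Let $F'$ be the result of differentiating $F$ once in the first coordinate of each $a_k$. The gradient of $\varphi_0$ is bounded in $L^2(\R^3)$ uniformly in $\alpha$, so Minkowski's inequality gives $F'\in L^2(\R^{3r})$. The Fourier transform of $F'$ is an $L^2$ function annihilated by the non-zero polynomial $Q(i\xi)$. Thus $F'=0$. Integrating from infinity in each of the $r$ differentiated variables gives $F=0$.
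\end{proof}

\end{document}
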